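\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Proof}{\par\noindent{\em Proof. }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\Box$\smallskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\begin{center}
{\Large\bf Closed cracks for quasistatic brittle fracture\\[1mm] in two and three dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that in dimensions two and three the crack of every quasistatic evolution of Francfort--Marigo type in linearized elasticity is, at each time, essentially closed in the interior of the body. Weak evolutions are therefore strong ones. Nothing is assumed about the geometry of the crack, and the boundary datum need only be absolutely continuous in time. In particular, strong evolutions exist in planar linearized elasticity and in the three-dimensional scalar model. The proof combines Korn-type inequalities with a determinant estimate to bound the energy that a small crack can release during its entire history.
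\end{abstract}

\tableofcontents

\section{Introduction}

In the model of Francfort and Marigo \cite{FM}, a brittle body under a slowly varying boundary displacement carries at each time a closed crack and a displacement which is smooth away from it. The crack can only grow, the state is globally stable, and the energy is balanced. For planar cracks with a bounded number of components this can be implemented directly \cite{Ch,DT}. In general one passes to a weak formulation, in which the crack is a countable union of jump sets. Weak evolutions were constructed in \cite{FL} for scalar displacements, in \cite{DFT} for finite elasticity, and in \cite{FS} for planar linearized elasticity. A weak crack could be dense in the body, so a regularity theorem is needed to return to the original model.

For a single minimization such a theorem goes back to De Giorgi, Carriero and Leaci \cite{DCL}. In linearized elasticity it became accessible through Korn-type inequalities for functions with a small jump set (see \cite{CCF,F1,CCS}). It was proved in \cite{CFI} in the plane and in \cite{CCI} in all dimensions; see \cite{La} for finer properties. These proofs compare a minimizer with a competitor in which the crack has been removed from a ball.

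In an evolution only the latest increment of the crack may be removed, and the errors of this comparison add up over the time steps. The only closedness result for general cracks that we know of is due to Babadjian and Giacomini \cite{BG} and concerns the planar scalar model. It uses the fact that a short crack misses some circle, which isolates the inner part of the crack throughout its history. In three dimensions a crack of small area may cross every sphere, for instance as a bundle of thin tubes, and the inner part can be loaded through these tubes again and again. The aim of this article is to treat that situation, for the full system of linearized elasticity.

Let $n\in\{2,3\}$, let $\Omega\subset\Omega'\subset\R^n$ be open and bounded, and write $\Ha=\Ha^{n-1}$. Let $\C$ be a constant symmetric positive definite tensor on symmetric matrices, and set
\[
\langle\xi,\zeta\rangle=\int\C\xi:\zeta\,dx,\qquad \|\xi\|^2=\langle\xi,\xi\rangle .
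\]
We fix a datum $g\in W^{1,1}(0,T;H^1(\Omega';\R^n))$ and a closed, possibly empty, initial crack $\Gamma_0$ with $\Ha(\Gamma_0)<\infty$. Let $AD(t)$ be the set of $v\in GSBD^2(\Omega')$ with $v=g(t)$ a.e.\ in $\Omega'\setminus\Omega$. Inclusions between cracks are understood up to $\Ha$-null sets.

\begin{definition}\label{def}
{\normalfont A \emph{quasistatic evolution} consists of functions $u(t)\in AD(t)$ and increasing Borel sets $\Gamma(t)\supset J_{u(t)}$ of finite measure, $t\in[0,T]$, such that:
\begin{itemize}
\item[(a)] $u(0)$ minimizes $\frac12\|e(v)\|^2+\Ha(J_v\setminus\Gamma_0)$ in $AD(0)$, and $\Gamma(0)=\Gamma_0\cup J_{u(0)}$;
\item[(b)] $u(t)$ minimizes $\frac12\|e(v)\|^2+\Ha(J_v\setminus\Gamma(t))$ in $AD(t)$;
\item[(c)] the energy $W(t)=\frac12\|e(u(t))\|^2+\Ha(\Gamma(t))$ satisfies
\[
W(t)=W(0)+\int_0^t\langle e(u(\tau)),e(\dot g(\tau))\rangle\,d\tau .
\]
\end{itemize}}
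\end{definition}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $n\in\{2,3\}$ and let $(u,\Gamma)$ be a quasistatic evolution. Let $\Gamma^*(t)$ be the support in $\Omega$ of the restriction of $\Ha$ to $\Gamma(t)$. Then the following holds for every $t\in[0,T]$.
\begin{itemize}
\item[(i)] $\Ha\big(\Gamma^*(t)\,\triangle\,(\Gamma(t)\cap\Omega)\big)=0$, and $u(t)$ is a smooth solution of ${\rm div}\,\C e(u)=0$ in the open set $\Omega\setminus\Gamma^*(t)$.
\item[(ii)] If $x\in\Gamma^*(t)$, $r\le r_0$ and $Q_r(x):=x+(-r,r)^n\subset\subset\Omega\setminus\Gamma_0$, then
\[
\Ha(\Gamma(t)\cap Q_r(x))\ge r^{n-1}|\log r|^{-\beta}.
\]
\end{itemize}
Here $\beta$ depends only on $\C$, and $r_0>0$ depends in addition on $\int_0^T\|e(\dot g)\|\,dt$ and $\Ha(\Gamma(T))$. The same statements hold for the scalar model, in which $u(t)\in GSBV^2(\Omega')$ and $e(u)$ is replaced by $\nabla u$.
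\end{theorem}

The sets $\Gamma^*(t)$ are increasing and relatively closed. We may thus use them in place of $\Gamma(t)\cap\Omega$ in Definition \ref{def}. We call an evolution \emph{strong} if its cracks are relatively closed in $\Omega$ and its displacements are smooth on the complement.

\begin{corollary}\label{cor}
Strong quasistatic evolutions exist in planar linearized elasticity under the assumptions of \cite{FS}, and in the three-dimensional scalar model under the assumptions of \cite{FL}.
\end{corollary}

We do not construct weak evolutions here. For three-dimensional linearized elasticity, Theorem \ref{th:main} is a regularity theorem which applies to every weak evolution, however obtained. Unlike \cite{BG}, we treat neither the Dirichlet boundary nor a density bound without the logarithm. The logarithm causes no loss in (i).

Let us describe the proof. Suppose that, after rescaling, the crack area and the elastic energy in a cube are at most $\mu\ll1$. Divide the time interval into $N$ steps. By the energy balance, the area created near the center is bounded by the total cost of undoing the $N$ crack increments, up to an error $N^{-1/2}$. Estimating the steps separately would give the useless bound $N\mu$. We show that the total cost is at most $C\mu^2\log^7N$.

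To see why, heal the crack in a collar of thickness $\lambda$, at a price of order $\lambda\mu$. The body inside the collar then communicates with the exterior through about $\mu/\lambda$ modes which feel the crack. A costly step lowers the determinant of the stiffness matrix of these modes. The determinant cannot fall too far, because a very soft connection can be severed by a cheap cut. Each scale therefore contributes $\lambda\mu\cdot\mu/\lambda=\mu^2$, up to logarithms. This count of modes is the essential use of $n\le3$. Finally, the error $N^{-1/2}$ is global and can be shared among many cubes. This removes the logarithm at $\Ha$-almost every point.

Several devices are borrowed. The healing construction follows \cite{CCI}, and the use of segments which avoid the jump set comes from \cite{CCF}. Summing relative increments by a determinant is the `elliptical potential' argument of linear regression (see e.g.\ \cite{APS}). Iterating Caccioppoli's inequality to obtain approximations of low rank is familiar from \cite{BH}.

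Section \ref{sec:pre} collects the facts on $GSBD$ that we need and a decay estimate for the elastic energy. Section \ref{sec:trunc} proves the existence of cheap cuts. Section \ref{sec:local} contains the bound on the total cost, and Section \ref{sec:main} the proofs of Theorem \ref{th:main} and Corollary \ref{cor}.

\section{Preliminaries}\label{sec:pre}

We write $Q_r=Q_r(0)$. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $tQ$ is the concentric cube of side $t\ell(Q)$. Two cubes \emph{touch} if their closures meet. The norm $\|\cdot\|$ taken over a set $U$ is denoted by $\|\cdot\|_U$. Essential boundaries and perimeters are taken in $\R^n$. Rigid motions are always infinitesimal ones. Constants $C,c$ depend only on $n$ and $\C$.

\subsection{Generalized special functions of bounded deformation}

We refer to \cite{AFP} for $BV$ functions and Caccioppoli partitions. The vector space $GSBD^2(U)$ consists of those $v\in GSBD(U)$, in the sense of \cite{DM}, with $e(v)\in L^2$ and $\Ha(J_v)<\infty$. If $G$ has finite perimeter, then $v\chi_G\in GSBD^2$, with strain $e(v)\chi_G$ and jump set in $J_v\cup\partial^*G$. We use three further facts.

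First, $v$ has an approximate limit at $\Ha$-a.e.\ point of $M\setminus J_v$ whenever $M$ is rectifiable \cite{DM}. Second, by slicing \cite{DM}, for a.e.\ pair $(y,y')$ whose segment lies in $U\setminus J_v$,
\begin{equation}\label{eq:slice}
|(v(y')-v(y))\cdot(y'-y)|\le|y'-y|^2\int_0^1|e(v)|(y+t(y'-y))\,dt .
\end{equation}
The third is a consequence of the compactness theorem in \cite{CC}.

\begin{theorem}\label{th:closure}
If $v_k\in GSBD^2(U)$ converge a.e.\ to a finite function $v$ and $\|e(v_k)\|+\Ha(J_{v_k})$ is bounded, then $v\in GSBD^2(U)$, $e(v_k)\rightharpoonup e(v)$, and $\Ha(J_v\cap U')\le\liminf_k\Ha(J_{v_k}\cap U')$ for all open $U'\subset U$.
\end{theorem}

\subsection{Korn-type inequalities}

The following result of Cagnetti, Chambolle and Scardia \cite{CCS} extends the planar inequality of \cite{F1}.

\begin{theorem}\label{th:ccs}
Let $Q$ be a cube and $v\in GSBD^2(Q)$. There are $\omega\subset Q$ and $\tilde v\in H^1(Q;\R^n)$ with $\tilde v=v$ in $Q\setminus\omega$ and
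\[
\Per(\omega)\le C\Ha(J_v),\qquad|\omega|\le C\Ha(J_v)^{\frac n{n-1}},\qquad\|e(\tilde v)\|_Q\le C\|e(v)\|_Q .
\]
In particular, $\|v-a\|_{L^2(Q\setminus\omega)}\le C\ell(Q)\|e(v)\|_Q$ for some rigid motion $a$.
\end{theorem}

Throughout, $\eta\in(0,1)$ is a small fixed constant. If $\Ha(J_v)\le\eta\ell(Q)^{n-1}$, then $\omega$ fills only a small fraction of $Q$. We often use that the mean modulus of a polynomial of degree at most two over a fixed fraction of a cube controls its maximum on the cube. We also need \cite[Theorem 2.9]{F2}, which we state after rescaling.

\begin{theorem}\label{th:gbv}
Let $v\in GSBD^2(B_r)$ and let $v_k^M$ be the truncation of its $k$-th component at height $M$. Then $v_k^M\in BV(B_r)$ and
\[
|Dv_k^M|(B_r)\le CM(\Ha(J_v)+r^{n-1})+Cr^{n/2}\|e(v)\|_{B_r}.
\]
\end{theorem}

\subsection{Stable displacements}

We call $u\in GSBD^2(U)$ \emph{$K$-stable} if $J_u\subset K$ and
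\begin{equation}\label{eq:stable}
|\langle e(u),e(z)\rangle|\le\sqrt2\,\|e(z)\|\,\Ha(J_z\setminus K)^{1/2}
\end{equation}
for all $z\in GSBD^2(U)$ with compact support. Comparing $u(t)$ with $u(t)+hz$ in (b) and optimizing over $h\in\R$, we obtain \eqref{eq:stable} for $u(t)$ and $\Gamma(t)$, even for all $z$ vanishing outside $\Omega$. Stability is preserved by the rescaling $r^{-1/2}u(x+r\,\cdot)$. The choice $z=u\chi_G$ gives
\begin{equation}\label{eq:upper}
\|e(u)\|_G^2\le2\Per(G)\qquad\text{for }G\subset\subset U .
\end{equation}
The next lemma is a variant of the decay estimates in \cite{DCL,CCI}.

\begin{lemma}\label{lem:decay}
There are $\vartheta\in(0,\frac14)$, $\eta_0>0$ and $C_1\ge1$ such that, if $u$ is $K$-stable in $Q_1$ and $m:=\Ha(K)\le\eta_0$, then
\[
\vartheta^{1-n}\|e(u)\|^2_{Q_\vartheta}\le\tfrac14\|e(u)\|_{Q_1}^2+C_1m .
\]
\end{lemma}

\Proof Let $\tilde u,\omega$ be given by Theorem \ref{th:ccs}. By \eqref{eq:upper}, $\|e(u)\|^2_{\omega\cap Q_{1/2}}\le Cm$. Let $a$ be rigid and let $\varphi$ be a cutoff between $Q_\vartheta$ and $Q_{2\vartheta}$. Testing \eqref{eq:stable} with $\varphi^2(\tilde u-a)\chi_{Q_1\setminus\omega}$ and using Young's inequality, we get altogether
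\[
\|e(u)\|_{Q_\vartheta}^2\le C\vartheta^{-2}\|\tilde u-a\|^2_{L^2(Q_{2\vartheta})}+Cm .
\]
We claim that for $m\le\eta_0(\vartheta)$ the infimum over $a$ of the squared $L^2$-norm is at most $C\vartheta^{n+2}\|e(u)\|^2$. Indeed, ${\rm div}\,\C e(u)=0$, and $e(u)-e(\tilde u)$ vanishes outside $\omega$. Along any sequence with $m\to0$, the functions $\tilde u/\|e(u)\|$ therefore subconverge in $L^2$, modulo rigid motions, to a solution $h$ of ${\rm div}\,\C e(h)=0$ with $\|e(h)\|\le C$. The claim follows from interior regularity for $h$. It remains to choose $\vartheta$ small. \eop

\section{A truncation estimate}\label{sec:trunc}

We show that the region where a displacement is very large can be separated from the region where it is small by a cheap cut. For scalar functions a level set does this. In $GSBD$ level sets fail, since a rotating piece of the body crosses many levels. A related planar statement, with an unspecified constant, is proved in \cite{FS}. We need an explicit bound.

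\begin{theorem}\label{th:trunc}
Let $\eps\in(0,\frac12)$ and $v\in GSBD^2(Q_1)$ with $\Ha(J_v)\le1$ and $\|e(v)\|\le1$. Then there is a set of finite perimeter $G\subset Q_1$ with
\[
\Ha\big((\partial^*G\cap Q_1)\setminus J_v\big)\le\eps,\qquad|\{|v|\le1\}\setminus G|\le\eps,
\]
such that $|v|\le\exp(C\log^2\eps)$ a.e.\ in $G$.
\end{theorem}

\Proof In this proof $\alpha\lesssim\alpha'$ means $\alpha\le\eps^{-C}\alpha'$. Extend $v$ by zero, set $J=J_v\cup\partial Q_1$, and let $\nu(B)=\Ha(J\cap B)+\|e(v)\|_B^2$. Vitali's lemma gives a union of balls $X$ with $\Per(X)\le\eps/6$ and
\begin{equation}\label{eq:morrey}
\nu(B_r(x))\le C\eps^{-1}r^{n-1}\qquad\text{for all }x\notin X,\ r>0 .
\end{equation}

\step{Step I (Roots):} For $x\in Q_1$ and $\xi\in S^{n-1}$ let $s(x,\xi)\le2\sqrt n$ be the length of the component of $(x+\R\xi)\setminus J$ containing $x$. The integral of $1/s$ over a component is one. Hence, by the area formula,
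\begin{equation}\label{eq:segments}
\int_{Q_1}s(x,\xi)^{-1}\,dx\le\Ha(J)\le C .
\end{equation}
A dyadic cube $Q\subset Q_1$ of side $\ell$ is \emph{good} if $\Ha(J\cap3Q)\le\eta\ell^{n-1}$. Let $a_Q,\omega_Q$ be given by Theorem \ref{th:ccs} in $Q$. For small $\eta$ we have $|\omega_Q|\le|Q|/100$, and $s\ge\ell$ on nine tenths of $Q\times S^{n-1}$.

Put $R=C_0/\eps$ with $C_0$ large. A good cube is a \emph{root} if $s\le R\ell$ on at least half of $Q\times S^{n-1}$. Then $\ell\le s\le R\ell$ on two fifths of this set. A given pair $(x,\xi)$ satisfies these inequalities for at most $C\log R$ dyadic cubes containing $x$. Thus \eqref{eq:segments} yields
\begin{equation}\label{eq:roots}
\sum\nolimits_{Q\text{ root}}\ell(Q)^{n-1}\le CR\log R\lesssim1 .
\end{equation}

\step{Step II (Covering by almost rigid pieces):} We claim that there is $1\le\sigma\lesssim1$ such that for a.e.\ $x\in Q_1\setminus X$ some root $Q$ satisfies
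\begin{equation}\label{eq:belongs}
|x-x_Q|\le R\ell(Q),\qquad|v(x)-a_Q(x)|\le\sigma .
\end{equation}
For a.e.\ $x$, all small dyadic cubes containing $x$ are good, and $a_Q(x)\to v(x)$ by approximate continuity. So we can start from a good cube $Q\ni x$ with $|v(x)-a_Q(x)|\le1$. It suffices to prove the following. If a good cube $Q$ of side $\ell$ is not a root and $|x-x_Q|\le R\ell$, then there is a good cube $Q'$ of side $2\ell$ with
\begin{equation}\label{eq:inherit}
|x_{Q'}-x_Q|\le R\ell,\qquad|a_{Q'}(x)-a_Q(x)|\lesssim\ell^{1/2}.
\end{equation}
Indeed, this step can be iterated and the errors are summable. The iteration stops, since every good cube with $R\ell\ge2\sqrt n$ is a root.

As $Q$ is not a root, the segment $[y,y+\frac12R\ell\xi]$ avoids $J$ for a quarter of the pairs $(y,\xi)\in Q\times S^{n-1}$. So the set $\mathcal P$ of pairs $(y,y')$ with $y\in Q$, $|y'-y|<R\ell/2$ and $[y,y']\cap J=\emptyset$ has measure at least $\frac14|Q||B_{R\ell/2}|$. The points $y'$ lie in dyadic cubes of side $2\ell$ in $Q_1$ of total volume at most $2|B_{R\ell/2}|$. By \eqref{eq:morrey}, those which are not good have total volume at most
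\[
C\eps^{-1}(R\ell)^{n-1}\ell\le\tfrac1{20}|B_{R\ell/2}|
\]
if $C_0$ is large. Hence $\mathcal P$ fills a tenth of $Q\times Q'$ for some good $Q'$. After discarding the pairs with $y\in\omega_Q$ or $y'\in\omega_{Q'}$, a twentieth remains.

We average \eqref{eq:slice} over the remaining pairs. By \eqref{eq:morrey} and H\"older's inequality, the mean of the integral in \eqref{eq:slice} is $\lesssim\ell^{-1/2}$. Likewise, the means of $|v(y)-a_Q(y)|$ and $|v(y')-a_{Q'}(y')|$ are $\lesssim\ell^{1/2}$. Setting $b=a_{Q'}-a_Q$, we infer that the polynomial
\[
(a_{Q'}(y')-a_Q(y))\cdot(y'-y)=b(y')\cdot(y'-y)
\]
has mean modulus $\lesssim\ell^{3/2}$ there. It is therefore $\lesssim\ell^{3/2}$ on all of $Q\times Q'$. Differentiating in $y$ gives $|b|\lesssim\ell^{1/2}$ on $Q'$. Since $b$ is affine and $R\lesssim1$, this proves \eqref{eq:inherit}.

Enumerate the roots occurring in \eqref{eq:belongs} by $j\ge1$, in order of nonincreasing size. Let $a_j$ be the rigid motion of the $j$-th root $Q$, and let $B_j$ be the ball with center $x_Q$ and radius $r_j=2R\ell(Q)$. Add the ball $B_0$ with center $0$ and radius $r_0=4R$, and set $a_0=0$. By \eqref{eq:morrey}, $\nu(B_j)\lesssim r_j^{n-1}$. Theorem \ref{th:gbv} and the coarea formula give $t_j\in(\sigma,2\sigma)$ such that
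\[
G_j=\{x\in B_j:\ |v(x)-a_j(x)|_\infty<t_j\}
\]
has perimeter $\lesssim r_j^{n-1}$. These sets cover almost all of $Q_1\setminus X$. By \eqref{eq:roots},
\[
p:=\sum\nolimits_j\big(\Per(G_j)+r_j^{n-1}\big)\lesssim1 .
\]

\step{Step III (Removing hinges):} Fix an integer $M\lesssim1$ with $M\ge C_0p/\eps$, and let $B_j^*=4MB_j$ be the concentric ball. The function $f=\sum_j\chi_{3B_j^*}$ has total variation $\lesssim1$. So for some integer $\Lambda\lesssim1$ the set $X'=\{f>\Lambda\}$ has perimeter at most $\eps/6$.

If $B_j\not\subset X'$, there are at most $\Lambda$ indices $i<j$ with $B_i^*\cap B_j^*\ne\emptyset$, because $B_j\subset3B_i^*$ for each of them. For these pairs and $\delta\in(0,\frac12)$ let
\[
Y_{ij}=\big\{y\in B_j^*:\ |a_i(y)-a_j(y)|<\delta\sup\nolimits_{B_j^*}|a_i-a_j|\big\}.
\]
This set is open and convex. The two largest singular values of a skew matrix coincide, so $Y_{ij}$ lies within distance $C\delta Mr_j$ of an $(n-2)$-plane. Hence $\Per(Y_{ij})\le C\delta(Mr_j)^{n-1}$. We can thus choose $\delta$ with $\delta^{-1}\lesssim1$ such that $Y=X\cup X'\cup\bigcup Y_{ij}$ has perimeter at most $\eps/2$. By the isoperimetric inequality, $|Y|\le\eps$.

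\step{Step IV (Chains of pieces):} The sets $P_j=(G_j\cap Q_1)\setminus(Y\cup\bigcup_{i<j}G_i)$, together with $Y\cap Q_1$, form a Caccioppoli partition of $Q_1$ of total perimeter at most $Cp$. Call $i\neq j$ \emph{adjacent} if $\Ha((\partial^*P_i\cap\partial^*P_j)\setminus J)>0$. At almost every point $y$ of such an interface, $v$ has an approximate limit and $Y$ has density zero. So there is a \emph{junction} $y\in\overline{B_i}\cap\overline{B_j}$ which lies in none of the sets $Y_{i'j'}$ and satisfies $|a_i(y)-a_j(y)|\le C\sigma$.

Let $G^l$ be the union of the $P_j$ at graph distance at most $l$ from the index $0$. Outside $J\cup\partial^*Y$, the boundary of $G^l$ consists of interfaces between pieces at distances $l$ and $l+1$. These are disjoint for different $l$. For some $l<M$ they have measure at most $Cp/M\le\eps/2$. The set $G=G^l\supset P_0$ then has the first two properties in the theorem.

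To bound $v$ on $G$, consider a chain of at most $\min\{M,2^k\}$ distinct, successively adjacent indices, and let $i$ be the smallest of them. We claim that
\begin{equation}\label{eq:chain}
|a_i-a_h|\le T_k\quad\text{on }\overline{B_h}\quad\text{for each member $h$ of the chain},
\end{equation}
where $T_0=0$ and $T_k=T_{k-1}+\delta^{-1}(2T_{k-1}+C\sigma)$. Split the chain into two halves, with smallest indices $i<j$. All balls of the half containing $i$ lie in $B_i^*$, and all balls of the other half lie in $B_j^*$. At the junction $y$ between the halves, the inductive hypothesis gives $|a_i(y)-a_j(y)|\le2T_{k-1}+C\sigma$. Since $P_j$ is not null, $B_j\not\subset X'$, so $Y_{ij}$ is defined. As $y\in B_j^*\setminus Y_{ij}$,
\[
\sup\nolimits_{B_j^*}|a_i-a_j|\le\delta^{-1}(2T_{k-1}+C\sigma).
\]
This proves \eqref{eq:chain}. Applying it to shortest chains starting at $0$, with $k=\lceil\log_2M\rceil$, we find $|v|\le C\sigma(3/\delta)^k\le\exp(C\log^2\eps)$ on $G$. \eop

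\section{The local estimate on a cube}\label{sec:local}

In the following theorem $c_i$ is the cost of undoing the $i$-th increment of the crack in $Q_{1/4}$.

\begin{theorem}\label{th:local}
There is $\mu_0>0$ with the following property. Let $0<\mu\le\mu_0$ and $N\ge1/\mu$. Let $K_0\subset\dots\subset K_N=K\subset Q_1$ be Borel sets, and let $u_i$ be $K_i$-stable in $Q_1$ for $1\le i\le N$. Assume that $\Ha(K)\le\mu$ and $\|e(u_i)\|^2\le\mu$ for all $i$. Then there are $z_i\in GSBD^2(Q_1)$ with compact support such that the numbers
\[
c_i=\|e(z_i)\|^2+\Ha(J_{z_i}\setminus K_i)+\Ha\big((J_{u_i+z_i}\cap Q_{1/4})\setminus K_{i-1}\big)
\]
satisfy $\sum_{i=1}^Nc_i\le C\mu^2\log^7N$.
\end{theorem}

We begin with two lemmas. Let $\lambda\le10^{-4}$ be a power of two and let $s\in[\frac12,\frac34]$ be a multiple of $\lambda$. The dyadic cubes of side $\lambda$ are called \emph{cells}. We set
\begin{gather*}
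D=Q_s,\qquad A=\{||x|_\infty-s|<100\lambda\},\qquad Z=\{s-90\lambda<|x|_\infty<s\},\\
w_{\lambda,s}(x)=\max\{\lambda,||x|_\infty-s|\}^{-2}.
\end{gather*}

\subsection{Healing the crack in a collar}

It is essential that the set $\Sigma$ below does not depend on $u$.

\begin{lemma}\label{lem:heal}
For each Borel set $K\subset Q_1$ of finite measure there is $\Sigma\subset A$ such that:
\begin{itemize}
\item[(i)] In $Z$, the set $\Sigma$ is a union of faces of cells. Moreover, $\int_\Sigma w\,d\Ha\le C\int_{K\cap A}w\,d\Ha$ for $w=1$ and for all $w=w_{\lambda',s'}$ with $\lambda'\ge\lambda$.
\item[(ii)] For every $u\in GSBD^2(Q_1)$ with $J_u\subset K$ there is $\hat u\in GSBD^2(Q_1)$ with $\hat u=u$ outside $A$, $J_{\hat u}\subset(J_u\setminus A)\cup\Sigma$ and $\|e(\hat u)\|_A\le C\|e(u)\|_A$.
\end{itemize}
\end{lemma}

\Proof Decompose $A$ into the maximal dyadic cubes $q$ with $\ell(q)\le\lambda$ and $9q\subset A$. Sides of touching cubes differ by a factor at most two, the cubes $3q$ have bounded overlap, and all cubes touching $Z$ are cells. Take a partition of unity $(\varphi_q)$ with $\varphi_q$ supported in $\frac98q$ and $|\nabla\varphi_q|\le C/\ell(q)$.

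Call $q$ bad if $\Ha(K\cap3q)>\eta\ell(q)^{n-1}$. Let $V$ be the union of the cubes which touch a bad cube, and let $\Sigma$ be the union of their boundaries. The weights in (i) vary by a bounded factor over distances of order $\lambda$, so (i) holds.

For the cubes $q$ which are not bad, let $a_q,\omega_q$ be given by Theorem \ref{th:ccs} in $3q$. If two of them touch, then
\begin{equation}\label{eq:neighbors}
\|a_q-a_{q'}\|_{L^2(3q)}\le C\ell(q)\|e(u)\|_{3q\cup3q'}.
\end{equation}
Define $\hat u=\sum_q\varphi_qa_q$ in $A\setminus V$, $\hat u=0$ in $V$, and $\hat u=u$ outside $A$.

To see that no new jump arises on $\partial A$, we approximate. For large $k$, let $u_k$ be equal to
\[
u+\sum\nolimits_{\ell(q)\ge2^{-k}}\varphi_q(a_q-u),
\]
except that $u_k=0$ on $V$ and on the sets $\omega_q$ with $\ell(q)\in\{2^{-k},2^{-k-1}\}$. Since $\sum\nabla\varphi_q=0$, Theorem \ref{th:ccs} and \eqref{eq:neighbors} give $\|e(u_k)\|_A\le C\|e(u)\|_A$. The part of $J_{u_k}$ outside $(J_u\setminus A)\cup\Sigma$ has measure at most
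\[
C\Ha\big(\{x\in K\cap A:\ {\rm dist}(x,\partial A)\le C2^{-k}\}\big)\to0 .
\]
As $u_k\to\hat u$ a.e., (ii) follows from Theorem \ref{th:closure}, applied on the complements of compact subsets of $(J_u\setminus A)\cup\Sigma$. \eop

\subsection{Counting the modes which feel the crack}

For a Borel set $F$ let
\[
\V(F)=\{v\in GSBD^2(D):J_v\subset F\}.
\]
Let $\V_0(F)$ be the subspace of functions vanishing on the outermost layer of cells of $D$. They are extended by zero outside $D$. Let $P_F$ be the $\langle\cdot,\cdot\rangle$-orthogonal projection onto the closure of $e(\V_0(F))$.

Suppose that $F\subset D$ has finite measure and is a union of faces of cells in $Z$. Let $F^*$ be the union of those faces which lie in $\{|x|_\infty\ge s-20\lambda\}$. The space of equilibrium strains for this reference crack is
\[
\mathcal E=\{e(h):\ h\in\V(F^*),\ P_{F^*}e(h)=0\}.
\]
Functions in $\V(F^*)$ are $H^1$ on each cell. By Korn's inequality $e(\V_0(F^*))$ is closed, so $(1-P_{F^*})e(h)\in\mathcal E$ for every $h\in\V(F^*)$.

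\begin{lemma}\label{lem:trace}
Every finite orthonormal family $(\xi_\alpha)$ in $\mathcal E$ satisfies
\[
\sum\nolimits_\alpha\|P_F\xi_\alpha\|^2\le C\int_Fw_{\lambda,s}\,d\Ha .
\]
\end{lemma}

\Proof Decompose $D$ into the maximal dyadic cubes $Q$ which are cells or satisfy $\ell(Q)>\lambda$ and $99Q\subset D$. Then $\ell(Q)$ is comparable to $\max\{\lambda,{\rm dist}(Q,\partial D)\}$, and all cubes in $Z$ are cells. Let $(\varphi_Q)$ be a partition of unity as before, and put $\theta_Q=\ell(Q)^{1-n}\Ha(F\cap9Q)$. Since $n\le3$,
\begin{equation}\label{eq:thetasum}
\sum\nolimits_Q\theta_Q\le C\int_Fw_{\lambda,s}\,d\Ha .
\end{equation}
Let $\theta_Q^*$ be the sum of the $\theta_{Q'}$, and $Q^*$ the union of the $3Q'\cap D$, over the cubes $Q'$ touching $Q$. Call $Q$ \emph{outer} if it lies in $\{|x|_\infty>s-15\lambda\}$. Any other cube is \emph{light} if $\theta_Q\le\eta$, and \emph{heavy} if not. If $Q$ is light and $9Q\subset Z$, then $9Q$ contains no face of $F$. In particular, $9Q$ does not meet $F^*$ for any light $Q$.

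\step{Step I (Localization):} Let $v\in\V_0(F)$. Set $v_Q=v$ for outer cubes and $v_Q=0$ for heavy cubes. For light cubes let $v_Q,\omega_Q$ be the Sobolev function and the exceptional set of Theorem \ref{th:ccs} in $3Q$. Then $\tilde v=\sum\varphi_Qv_Q\in\V_0(F^*)$. For $\xi\in\mathcal E$ we thus have
\[
\langle\xi,e(v)\rangle=\sum\nolimits_Q\langle\xi\chi_Q,e(v)-e(\tilde v)\rangle .
\]

Suppose that $Q$ touches no heavy cube. If it touches an outer cube, then $\tilde v=v$ on $Q$. Otherwise all cubes $Q'$ touching $Q$ are light. The functions $v_Q$ and $v_{Q'}$ agree on most of $3Q\cap3Q'$, so by the Korn--Poincar\'e inequality they differ there by at most $C\ell(Q)\|e(v)\|_{Q^*}$ in $L^2$. Hence $\|e(v)-e(\tilde v)\|_Q\le C\|e(v)\|_{Q^*}$. This difference vanishes outside $\bigcup\omega_{Q'}$, a set of measure at most $C\theta_Q^*|Q|$. Interior regularity gives $\sup_Q|\xi|^2\le C|Q|^{-1}\|\xi\|^2_{3Q}$. Therefore
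\begin{equation}\label{eq:onecube}
|\langle\xi\chi_Q,e(v)-e(\tilde v)\rangle|\le C(\theta_Q^*)^{1/2}\|\xi\|_{3Q}\|e(v)\|_{Q^*}.
\end{equation}

Now let $Q$ touch a heavy cube, so that $\theta_Q^*>\eta$. On $Q\cap{\rm supp}\,\varphi_{Q'}$, each $v_{Q'}$ is within $C\ell(Q)\|e(v)\|_{Q^*}$ of a rigid motion in $L^2$. Up to an error of norm $C\|e(v)\|_{Q^*}$, the field $(e(v)-e(\tilde v))\chi_Q$ thus lies in the span of the fields $\chi_Q\,a\odot\nabla\varphi_{Q'}$ with $a$ rigid. Let $\mathcal F$ be the sum of these spans over all such $Q$. Then $\dim\mathcal F\le C\sum\theta_Q$, and \eqref{eq:onecube} holds for these cubes too if $\xi\perp\mathcal F$.

By the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{eq:localized}
\|P_F\xi\|^2\le C\sum\nolimits_Q\theta_Q^*\|\xi\|_{3Q}^2\qquad\text{for }\xi\in\mathcal E\cap\mathcal F^\perp .
\end{equation}
The sum extends only over cubes at distance at least $14\lambda$ from $\partial D$.

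\step{Step II (A Hilbert--Schmidt bound):} We show that $\sum_\alpha\|\xi_\alpha\|_{3Q}^2\le C$ for these cubes. Rescale so that $\ell(Q)=1$. In $7Q$ the set $F^*$ is empty or a union of unit faces, so there are only finitely many configurations.

Let $h$ be an equilibrium in $7Q$ for this configuration. Subtract from $h$ its $L^2$-projection $a$ onto the strain-free functions with jumps in $F^*$. By Korn's inequality, the cellwise $H^1$-norm of $h-a$ is at most $C\|e(h)\|_{7Q}$. By Caccioppoli's inequality, $\|e(h)\|_{5Q}\le C\|h-a\|_{L^2(7Q)}$. So the restriction of equilibrium strains from $7Q$ to $5Q$ factors through the cellwise embedding $H^1\subset L^2$. Its singular values are therefore at most $Ck^{-1/n}$. The same holds for the restriction from $5Q$ to $3Q$. Both maps lie in the Schatten class of order four, so their composition is Hilbert--Schmidt, with norm at most $C$.

The sum in the lemma depends only on the span of the $\xi_\alpha$. We may thus assume that all but $\dim\mathcal F$ of them lie in $\mathcal F^\perp$. The lemma follows from \eqref{eq:localized} and \eqref{eq:thetasum}. \eop

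\subsection{Proof of the local estimate}

\noindent{\em Proof of Theorem \ref{th:local}.} We use a family of nested collars whose thickness decreases towards the center.

\step{Step I (Choice of collars):} Let $L=\lceil2\log_2N\rceil$. Let $\lambda_0$ be the largest power of two below $10^{-4}/(L+1)$, and set $\lambda_l=2^{-l}\lambda_0$ for $0\le l\le L$. Note that $N\lambda_L\le\mu$.

Divide $[\frac12,\frac34]$ into $L+1$ equal intervals, numbered from right to left. Choose $s_l$ uniformly at random among the multiples of $\lambda_l$ in the middle half of the $l$-th interval. Denote the objects associated with $\lambda_l,s_l$ by $D_l,A_l,Z_l,w_l,\V^l,\V_0^l$, and let $\Sigma_l$ be the set which Lemma \ref{lem:heal} provides for the final crack $K$. The collars $A_l$ are disjoint, and $D_0\supset\dots\supset D_L\supset Q_{1/2}$. For every $x$,
\begin{equation}\label{eq:average}
\E\,\chi_{A_l}(x)\le CL\lambda_l,\qquad\E\,w_l(x)\le CL\lambda_l^{-1}.
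\end{equation}
In Steps II--IV the radii $s_l$ are fixed.

\step{Step II (Auxiliary cuts):} We construct increasing sets $S_0\subset\dots\subset S_N$ which avoid all $Z_l$, and we work with the modified cracks
\[
F_i=\Big(K_i\setminus\bigcup\nolimits_lA_l\Big)\cup\bigcup\nolimits_l\Sigma_l\cup S_i .
\]
The \emph{ports} of level $l$ are the cells of side $\lambda_l$ in the two outermost layers of $D_l$. Two of them are \emph{separated} by $F$ if some set $G\subset D_l$ of finite perimeter with $\partial^*G\cap D_l\subset F$ contains one and is disjoint from the other. Since $F_i$ does not meet the interior of a port, not being separated by $F_i$ is an equivalence relation. Its \emph{classes} can only split as $i$ increases.

Put $\eps=\lambda_L^6$. Two ports in one class are \emph{weakly linked} if some $G\subset D_l$ with
\[
\Ha\big((\partial^*G\cap D_l)\setminus F_i\big)\le\eps
\]
contains more than half of one and at most half of the other.

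For $i=0,\dots,N$ we start from $S_i=S_{i-1}$, where $S_{-1}=\emptyset$, and repeat the following as long as a weakly linked pair exists at some level $l$. In each cell of each $Z_{l'}$ with $l'\ge l$, replace $G$ by the whole cell if it fills more than half of it, and by the empty set otherwise. By the relative isoperimetric and trace inequalities in the cells, the new set $G'$ satisfies $\Ha((\partial^*G'\cap D_l)\setminus F_i)\le C\eps$. This is less than the area of any face, so $\partial^*G'\setminus F_i$ avoids all $Z_{l'}$. We add $(\partial^*G'\cap D_l)\setminus F_i$ to $S_i$, which separates the pair.

Each repetition increases the number of classes. There are at most $C\lambda_L^{-2}$ ports altogether. So the construction terminates, and
\begin{equation}\label{eq:cuts}
\Ha(S_N)\le\lambda_L^3\le\lambda_L\mu,\qquad\Ha(F_N)\le C\mu .
\end{equation}

We claim that for each $y\in\V^l(F_i)$ there are rigid motions $a_{\mathfrak c}$, one for each class $\mathfrak c$ of level $l$, such that
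\begin{equation}\label{eq:ports}
\|y-a_{\mathfrak c}\|_{L^2(q)}\le\exp(CL^2)\|e(y)\|\qquad\text{for all }q\in\mathfrak c .
\end{equation}
By homogeneity it suffices to bound the left side by $\exp(CL^2)$ when $\|e(y)\|\le1$. For each port $q$ choose a rigid $a_q$ with $\|y-a_q\|_{L^2(q)}\le C$. Apply Theorem \ref{th:trunc}, rescaled to $D_l$, to $c\lambda_L^n(y-a_q)$. We obtain a set $G$ with $\Ha((\partial^*G\cap D_l)\setminus F_i)\le\eps$ which contains more than half of $q$ and on which $|y-a_q|\le\exp(CL^2)$. As there are no weak links, $G$ contains more than half of every port $q'$ in the class of $q$. Hence $|a_q-a_{q'}|\le\exp(CL^2)$ on $q'$, and \eqref{eq:ports} follows.

\step{Step III (The determinant estimate):} Fix $l$. Let $P_i^l$ be the projection associated with $F_i$ in $D_l$, and put $\Pi_i=P_i^l-P_{i-1}^l$. The reference crack $F^*$ and the space $\mathcal E$ of Lemma \ref{lem:trace} do not depend on $i$. Let $\Theta=\exp(CL^2)$ with $C$ large, and consider on $\mathcal E$ the positive quadratic forms
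\[
\Lambda_i(\xi)=\|(1-P_i^l)\xi\|^2+\Theta^{-2}\|\xi\|^2 .
\]
They satisfy $\Lambda_{i-1}(\xi)=\Lambda_i(\xi)+\|\Pi_i\xi\|^2$. Set $\kappa_{i,l}=1$ if the classes of level $l$ for $F_{i-1}$ and $F_i$ differ. Otherwise set
\[
\kappa_{i,l}=\min\Big\{1,\ \sup_{\xi\in\mathcal E\setminus\{0\}}\|\Pi_i\xi\|^2/\Lambda_i(\xi)\Big\}.
\]
We claim that
\begin{equation}\label{eq:kappa}
\sum\nolimits_{i=1}^N\kappa_{i,l}\le CL^2I_l,\qquad\text{where }I_l=\int_{F_N\cap D_l}w_l\,d\Ha .
\end{equation}
The ports form a connected graph under adjacency across faces, and two ports whose common face is not in $\Sigma_l$ are never separated. At most $CI_l$ of these faces lie in $\Sigma_l$. So the classes change at most $CI_l$ times.

For each of the other indices choose $\xi_i$ with $\|\Pi_i\xi_i\|^2\ge\frac12\kappa_{i,l}\Lambda_i(\xi_i)$, $\xi_i\neq0$. Restrict all forms to the span of the $\xi_i$. Then $\det\Lambda_{i-1}\ge(1+\frac12\kappa_{i,l})\det\Lambda_i$ for these indices, and $\det\Lambda_{i-1}\ge\det\Lambda_i$ for all $i$. Let $\rho_\alpha\in[0,1]$ be the eigenvalues of $\|P_N^l\cdot\|^2$ on this span. By convexity and Lemma \ref{lem:trace},
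\[
\log\frac{\det\Lambda_0}{\det\Lambda_N}\le-\sum_\alpha\log\Big(1-\frac{\rho_\alpha}{1+\Theta^{-2}}\Big)\le\log(1+\Theta^2)\sum_\alpha\rho_\alpha\le CL^2I_l .
\]
This proves \eqref{eq:kappa}. By Lemma \ref{lem:heal}(i) and \eqref{eq:cuts} we have $I_l\le C\int_Kw_l\,d\Ha+\mu$. Together with \eqref{eq:average} this gives
\begin{equation}\label{eq:total}
\E\sum_{i=1}^N\sum_{l=0}^L\lambda_l\kappa_{i,l}\le CL^4\mu .
\end{equation}

Next we relate $\kappa_{i,l}$ to the cost of the $i$-th step. On $\V^l(F_i)$ define the seminorm
\[
[y]_l=\inf\{\|e(z)\|:\ z\in\V_0^l(F_i),\ y-z\in\V^l(F_{i-1})\}.
\]
We claim that
\begin{equation}\label{eq:undo}
[y]_l\le\|P_i^le(y)\|+\sqrt{2\kappa_{i,l}}\,\|e(y)\|_{D_l}\qquad\text{if }\kappa_{i,l}<1 .
\end{equation}
In this case the classes for $F_i$ are already separated by $F_{i-1}$. Taking intersections of separating sets, we find $a\in\V^l(F_{i-1})$ with $e(a)=0$ which equals the rigid motion $a_{\mathfrak c}$ of \eqref{eq:ports} on each class $\mathfrak c$. Let $\varphi$ be a cutoff which is one on the outermost layer of cells and zero outside the ports, with $|\nabla\varphi|\le C/\lambda_l$. Put
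\[
h=\varphi(y-a)\in\V^l(F^*),\quad y_0=y-a-h\in\V_0^l(F_i),\quad\xi=(1-P_{F^*})e(h)\in\mathcal E .
\]
By \eqref{eq:ports}, $\|\xi\|\le\Theta\|e(y)\|$. Moreover $(1-P_i^l)\xi=(1-P_i^l)e(y)$. Hence $\Lambda_i(\xi)\le2\|e(y)\|^2$. Every $z\in y_0+\V_0^l(F_{i-1})$ is admissible for $[y]_l$, so
\[
[y]_l\le\|\Pi_ie(y_0)\|\le\|\Pi_ie(y)\|+\|\Pi_i\xi\| .
\]
This gives \eqref{eq:undo}.

If $k\ge l$ and $z$ is admissible for $[y]_l$, then $[y]_k=[z]_k$, where we restrict to $D_k$. Applying \eqref{eq:undo} to $z$ yields
\begin{equation}\label{eq:compare}
[y]_k\le3[y]_l\qquad\text{if }k\ge l\text{ and }\kappa_{i,k}<1 .
\end{equation}

\step{Step IV (Approximation at all scales):} Fix $i$, and assume that
\begin{equation}\label{eq:goodcollars}
\|e(u_i)\|_{A_l}^2+\Ha(K\cap A_l)\le CL^2\lambda_l\mu\qquad\text{for all }l .
\end{equation}
Let $\hat u^l$ be obtained from $u_i$ by healing the collars $A_l,\dots,A_L$ with Lemma \ref{lem:heal}. Then $\hat u^l\in\V^l(F_i)$ and $\|e(\hat u^l-u_i)\|^2\le CL^2\lambda_l\mu$. The set $N_l=S_N\cup\bigcup_{l'\ge l}\Sigma_{l'}$ contains $(F_i\cap D_l)\setminus K_i$, and $\Ha(N_l)\le CL^2\lambda_l\mu$. Stability \eqref{eq:stable} gives $\|P_i^le(u_i)\|^2\le2\Ha(N_l)$. Therefore $\|P_i^le(\hat u^l)\|^2\le CL^2\lambda_l\mu$.

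Subtracting from $\hat u^l$ an element of $\V_0^l(F_i)$ whose strain is close to $P_i^le(\hat u^l)$, we obtain $u^l$ such that $u^l-u_i$ has compact support in $Q_1$, $u^l\in\V^l(F_i)$, and
\begin{equation}\label{eq:levels}
J_{u^l}\subset K_i\cup N_l,\quad\|e(u^l-u_i)\|^2\le CL^2\lambda_l\mu,\quad\|P_i^le(u^l)\|^2\le\lambda_L\mu .
\end{equation}
Since $\V_0^l(F_i)\subset\V_0^{l-1}(F_i)$, we also have $\|P_i^le(u^{l-1})\|^2\le\lambda_L\mu$. Put $u^{-1}=0$. Then $\|e(u^l-u^{l-1})\|^2\le CL^2\lambda_l\mu$ for all $l\ge0$. For $l=0$ this uses $\lambda_0\ge c/L$.

We now construct $z_i$ with
\begin{equation}\label{eq:cost}
c_i\le CL^3\mu\Big(\lambda_L+\sum\nolimits_l\lambda_l\kappa_{i,l}\Big).
\end{equation}
If $\kappa_{i,0}=1$, apply Theorem \ref{th:ccs} to $u_i$ in $Q_{3/4}$ and take $z_i=(\tilde u_i-u_i)\chi_\omega$. Then $c_i\le C\mu\le CL\mu\lambda_0\kappa_{i,0}$.

Otherwise let $k$ be the largest index with $\kappa_{i,l}<1$ for all $l\le k$. By \eqref{eq:compare} and \eqref{eq:undo},
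\[
[u^k]_k\le3\sum_{l\le k}[u^l-u^{l-1}]_l\le CL\sqrt{\lambda_L\mu}+CL\sum_{l\le k}\sqrt{\kappa_{i,l}\lambda_l\mu}.
\]
By the Cauchy--Schwarz inequality there is an admissible $z$ for $[u^k]_k$ such that $\|e(z)\|^2$ is bounded by the right side of \eqref{eq:cost}. Let $z_i=u^k-z-u_i$. Then $J_{z_i}\subset K_i\cup N_k$, and in $Q_{1/4}$ the jump set of $u_i+z_i=u^k-z$ lies in $K_{i-1}\cup S_N$. By \eqref{eq:levels},
\[
c_i\le2\|e(z)\|^2+CL^2\lambda_k\mu .
\]
Either $k=L$, or $\kappa_{i,k+1}=1$ and so $\lambda_k=2\lambda_{k+1}\kappa_{i,k+1}$. In both cases \eqref{eq:cost} follows.

\step{Step V (Conclusion):} By \eqref{eq:average} and Markov's inequality, \eqref{eq:goodcollars} holds with probability at least $\frac34$. With probability at least $\frac34$, the sum $\sum_l\lambda_l\kappa_{i,l}$ is at most four times its expectation. For each $i$ separately we choose radii with both properties. Summing \eqref{eq:cost} and using \eqref{eq:total}, we obtain
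\[
\sum\nolimits_ic_i\le CL^3\mu(N\lambda_L+L^4\mu)\le CL^7\mu^2 .
\]
\eop

\section{Proof of the main result and application}\label{sec:main}

\subsection{Crack area and the energy balance}

The energy balance shows that a finite time step is almost a minimization step.

\begin{lemma}\label{lem:step}
Let $s\le t$, $\Delta=\Ha(\Gamma(t)\setminus\Gamma(s))$ and $\gamma=\int_s^t\|e(\dot g)\|\,d\tau$. For all $z\in GSBD^2(\Omega)$ with compact support,
\[
\Delta-\Ha(J_{u(t)+z}\setminus\Gamma(s))\le\tfrac32\|e(z)\|^2+\Ha(J_z\setminus\Gamma(t))+3\gamma^2+\gamma\sqrt{2\Delta}.
\]
The same holds for $t=0$, with $\Gamma_0$ in place of $\Gamma(s)$ and $\gamma=0$.
\end{lemma}

\Proof For $\tau\in[s,t]$ let $y=u(t)-u(\tau)-g(t)+g(\tau)$. Stability at the times $t$ and $\tau$ gives $\langle e(u(t)),e(y)\rangle=0$ and $|\langle e(u(\tau)),e(y)\rangle|\le\sqrt{2\Delta}\,\|e(y)\|$. Hence $\|e(y)\|\le\gamma+\sqrt{2\Delta}$, and
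\[
\|e(u(t))-e(u(\tau))\|\le2\gamma+\sqrt{2\Delta}.
\]
Let $d=g(t)-g(s)$. Use $u(t)+z-d$ as a competitor in (b) at time $s$, and add the energy balance (c) on $[s,t]$. The left side in the lemma is then at most
\[
\langle e(u(t)),e(z)\rangle+\tfrac12\|e(z-d)\|^2+\int_s^t\langle e(u(\tau))-e(u(t)),e(\dot g(\tau))\rangle\,d\tau .
\]
By \eqref{eq:stable}, the first term is at most $\frac12\|e(z)\|^2+\Ha(J_z\setminus\Gamma(t))$. This proves the inequality. The last assertion follows in the same way from (a). \eop

Fix $t$ and put $U=\Omega\setminus\Gamma_0$. For $Q_r(x)\subset\subset U$ define
\[
m(x,r)=\frac{\Ha(\Gamma(t)\cap Q_r(x))}{r^{n-1}},\qquad E(x,r)=\sup_{s\le t}\frac{\|e(u(s))\|^2_{Q_r(x)}}{r^{n-1}},
\]
and $M=m+E/(4C_1)$, with $C_1$ from Lemma \ref{lem:decay}. By \eqref{eq:upper}, $E\le C$. Let $\mu_1=\min\{\eta_0,\mu_0/(4C_1)\}$. Below, $C_g$ may depend also on $\int_0^T\|e(\dot g)\|\,d\tau$ and $\Ha(\Gamma(T))$.

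\begin{lemma}\label{lem:global}
Let $0<\mu\le\mu_1$ and $N\ge1/\mu$. For finitely many disjoint cubes $Q_{r_j}(x_j)\subset\subset U$ with $M(x_j,r_j)\le\mu$ we have
\[
\sum\nolimits_j\Ha\big(\Gamma(t)\cap Q_{r_j/4}(x_j)\big)\le C\mu^2\log^7N\sum\nolimits_jr_j^{n-1}+C_gN^{-1/2}.
\]
\end{lemma}

\Proof Choose $0=t_1\le\dots\le t_N=t$ such that the integrals of $\|e(\dot g)\|$ over the intervals $[t_{i-1},t_i]$ are equal. Set $K_0=\Gamma_0$, $K_i=\Gamma(t_i)$ and $u_i=u(t_i)$. Apply Theorem \ref{th:local} in each rescaled cube, with $4C_1\mu$ in place of $\mu$. Scale back, and let $z_i$ be the sum over all cubes of the resulting functions. With $Q'=\bigcup_jQ_{r_j/4}(x_j)$ we have
\begin{align*}
\Ha(J_{u_i+z_i}\setminus K_{i-1})\le{}&\Ha\big(K_i\setminus(K_{i-1}\cup Q')\big)+\Ha(J_{z_i}\setminus K_i)\\
&+\Ha\big((J_{u_i+z_i}\cap Q')\setminus K_{i-1}\big).
\end{align*}
Lemma \ref{lem:step} thus bounds $\Ha((K_i\setminus K_{i-1})\cap Q')$ by twice the total cost of the $i$-th step in all cubes, plus $3\gamma_i^2+\gamma_i\sqrt{2\Delta_i}$. We sum over $i$. Since $\gamma_i\le C_g/N$ and $\sum\Delta_i\le\Ha(\Gamma(T))$, the error terms add up to at most $C_gN^{-1/2}$. \eop

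\subsection{Proof of Theorem \ref{th:main}}

Call $(x,r)$ \emph{critical} if $M(x,r)\le\mu_1$ and $m(x,\vartheta r)>\frac14M(x,r)$. By Lemma \ref{lem:decay},
\begin{equation}\label{eq:half}
M(x,\vartheta r)\le\tfrac12M(x,r)\qquad\text{if $M(x,r)\le\mu_1$ and $(x,r)$ is not critical.}
\end{equation}

\step{Step I (The density bound):} Let $(x,r)$ be critical and $\mu=M(x,r)$. Lemma \ref{lem:global} for this one cube, with $N=\lceil(\mu r^{n-1})^{-3}\rceil$, gives
\[
c\le C\mu\log^7\frac1{\mu r}+C_g(\mu r^{n-1})^{1/2}.
\]
If $r_0$ is small, no pair with $r\le r_0$ and $M(x,r)\le|\log r|^{-8}$ is therefore critical. By \eqref{eq:half} this inequality then persists at the radii $\vartheta^jr$, and $m(x,\rho)\to0$ as $\rho\to0$.

Almost every point of $\Gamma(t)$ has positive upper density, and such points are dense in $\Gamma^*(t)$. Applying the above to one of them near $x$, with radius $r/2$, we conclude that
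\begin{equation}\label{eq:lower}
M(x,r)\ge c|\log r|^{-8}\qquad\text{for }x\in\Gamma^*(t),\ r\le r_0,\ Q_r(x)\subset\subset U .
\end{equation}
Suppose that $m(x,r)\le(\vartheta^{n-1}/4)^j$, where $4^{-j}\le\eta_0$. Then $m(x,\vartheta^ir)\le4^{-j}$ for $i\le j$. Iterating Lemma \ref{lem:decay} gives $M(x,\vartheta^jr)\le C4^{-j}$. By \eqref{eq:lower} this forces $j\le C\log|\log r|$. This proves (ii), after decreasing $r_0$.

\step{Step II (Essential closedness):} Let $X_k$ be the set of points $x$ for which some pair $(x,r)$ is critical with $2^{-k-1}<M(x,r)\le2^{-k}$. By Vitali's lemma there are disjoint critical cubes $Q_{r_j}(x_j)$ of this kind whose fivefold enlargements cover $X_k$. For large $k$ apply Lemma \ref{lem:global} to any finite subfamily, with $\mu=2^{-k}$ and $N=16^k$:
\[
c2^{-k}\sum r_j^{n-1}\le Ck^74^{-k}\sum r_j^{n-1}+C_g4^{-k}.
\]
Hence $\sum_jr_j^{n-1}\le C_g2^{-k}$ for all large $k$. It follows that the set of points belonging to infinitely many $X_k$ is $\Ha$-null.

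Let $x\in\Gamma^*(t)\cap U$ satisfy $m(x,r)\to0$ as $r\to0$. Since $E$ is bounded, Lemma \ref{lem:decay} gives $M(x,r)\to0$. If all small radii were noncritical, \eqref{eq:half} would make $M(x,r)$ decay like a power of $r$, contrary to \eqref{eq:lower}. So $x$ belongs to infinitely many $X_k$.

The set $\Gamma(t)$ has density zero at $\Ha$-a.e.\ point of its complement \cite{AFP}, and $\Gamma_0\subset\Gamma(t)$. Consequently $\Ha(\Gamma^*(t)\setminus\Gamma(t))=0$. By the definition of the support, $(\Gamma(t)\cap\Omega)\setminus\Gamma^*(t)$ is null as well.

In $\Omega\setminus\Gamma^*(t)$ the function $u(t)$ has no jump, so it lies in $H^1_{\rm loc}$ by Theorem \ref{th:ccs}. By \eqref{eq:stable} it solves ${\rm div}\,\C e(u)=0$, and it is therefore smooth. This proves (i).

\step{Step III (The scalar model):} Replace strains by gradients, rigid motions by constants, and Korn's inequality by Poincar\'e's. Theorem \ref{th:closure} becomes Ambrosio's closure theorem \cite{AFP}. Theorem \ref{th:trunc} follows from the coarea formula, with $G$ a sublevel set of $|v|$.

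For Theorem \ref{th:ccs}, apply the vectorial statement to $ve_1$. If $|\omega|>|Q|/2$, take instead $\omega=Q$ and $\tilde v=0$. Otherwise the gradient of the resulting Sobolev function equals $e_1\otimes\nabla v$ on half of $Q$. By Korn's inequality it is then controlled by $\nabla v$ on all of $Q$, and we take the first component. The rest of the proof is unchanged. \eop

\subsection{Existence of strong evolutions}

\noindent{\em Proof of Corollary \ref{cor}.} Evolutions satisfying Definition \ref{def} with $\Gamma_0=\emptyset$ are constructed in \cite{FS} for planar linearized elasticity. For the scalar model, in any dimension and for bounded data, they are constructed in \cite{FL}. Replace $\Gamma(t)$ by $\Gamma^*(t)\cup(\Gamma(t)\setminus\Omega)$. By Theorem \ref{th:main} this changes each crack by an $\Ha$-null set, so (a)--(c) remain valid. The new cracks are increasing and relatively closed in $\Omega$, and $u(t)$ is smooth on their complement in $\Omega$. \eop

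\end{document}
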